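\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newcommand{\gdn}{\mathbb{G}_{d,n}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title[Puzzles as solutions of Schubert problems]{Puzzles as solutions of Schubert problems: a determinantal construction for the Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M15, 14N15}

\begin{abstract}
We construct from each Knutson--Tao puzzle a point of the intersection of three Schubert varieties in the Grassmannian. If the triple ratios of the three flags are small, these points are distinct, reduced and rational, and they make up the whole intersection. Over a complete non-archimedean field, small means of absolute value less than $1$. Over $\mathbb{R}$ or $\mathbb{C}$ it means less than a constant that does not depend on the Grassmannian.
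\end{abstract}

\maketitle

A structure constant of the cohomology ring of the Grassmannian counts the points in which three general Schubert varieties meet. By a theorem of Knutson--Tao--Woodward \cite{ktw}, it also counts puzzles. Lakshmibai--Raghavan--Sankaran \cite{lrs} approached the (equivariant) structure constants by other means, namely determinants and degenerations. They computed the restrictions to torus fixed points from a degeneration whose components are families of lattice paths. Here we use determinants and a degeneration to go beyond the numbers: given three flags and a puzzle, we say which point of the intersection the puzzle is.

The closest earlier results are of two kinds. Vakil \cite{v1} breaks up the intersection of two Schubert varieties by a sequence of degenerations whose outcomes are in bijection with puzzles; see also \cite{k}. He deduces that every Schubert problem has instances with only real solutions \cite{v2}, and his degenerations underlie the numerical method of \cite{lmsvv}. The limits are taken one after another, and no explicit set of such instances results. Mukhin--Tarasov--Varchenko \cite{mtv} prove reality and transversality for flags osculating a real rational normal curve. For these flags Purbhoo \cite{pu} and Speyer \cite{sp} label the solutions by tableaux, and Karp--Purbhoo \cite{kp} obtain their Pl\"ucker coordinates as eigenvalues. But three osculating flags have no moduli. Another geometric reading of puzzles is in \cite{kz}, and there are now nonnegative formulas for all structure constants of the flag variety \cite{lam,st}. These works compute classes and numbers rather than points.

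Our first theorem (Theorem~\ref{tmain} in \S\ref{smain}) solves every three-flag Schubert problem on a punctured polydisc of full dimension in the space of triples of flags. The solutions are Laurent series with integer coefficients, one for each puzzle, and the labelling respects the threefold symmetry. The radius of the polydisc is independent of $d$ and $n$, although the number of solutions is unbounded. Over $\mathbb{R}$ all solutions are real, whatever the signs of the coordinates.

This is deduced from Theorem~\ref{tdet} in \S\ref{sdet}, which carries the main idea. We read a puzzle as a system of linear relations. It presents a vector space with three flags and a visible subspace, and the minors of the flags have leading terms that do not depend on the puzzle. So every puzzle can be adjusted to present the same three flags. Theorem~\ref{twalk} in \S\ref{swalk} makes the adjustment uniform in $n$, and \S\ref{spoly} treats more than three flags.

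For the puzzle with all labels $0$ our relations are those of the honeycomb network of Fock--Goncharov \cite[\S9]{fg}. Height functions go back to Thurston \cite{th}, and leading terms of network minors were found by means of extremal matchings by Muller--Speyer \cite{ms}. The new ingredient is the non-planar relation that we attach to a rhombus. We use the count of puzzles from \cite{ktw} and do not reprove it. We do not treat equivariant puzzles.

\section{The set up}\label{ssetup}

Let $K$ be a field, $\gdn$ the Grassmannian of $d$-dimensional subspaces of $K^n$, and $\Fl$ the variety of complete flags. Write $I(d,n)$ for the set of sequences $u=(u_1<\dots<u_d)$ in $\{1,\dots,n\}$, ordered componentwise. For a flag $E$, the Schubert variety
\[X(u,E)=\{\Lambda\in\gdn : \dim(\Lambda\cap E_{u_i})\ge i\text{ for all }i\}\]
has codimension $\sum_i(n-d+i-u_i)$. For a triple $\bu=(u^1,u^2,u^3)$ and flags $E^1,E^2,E^3$, let $X(\bu)$ be the scheme-theoretic intersection of the $X(u^j,E^j)$, and $\codim\bu$ the sum of their codimensions.

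Let $T$ be the triangle $x_1+x_2+x_3=n$, $x_j\ge0$, cut into unit triangles by the lines $x_j\in\ZZ$. Indices $1,2,3$ are taken modulo $3$, and \emph{vertex} means lattice point of $T$. Put
\[\alpha_1=(0,1,-1),\qquad \alpha_2=(-1,0,1),\qquad \alpha_3=(1,-1,0).\]
An edge of \emph{type $i$} is directed from a vertex $p$ to $p+\alpha_i$. The edges of a unit triangle then form a directed cycle. A unit triangle is \emph{up} if it points the same way as $T$, and \emph{down} otherwise. Let $S_j$ be the side $x_{j+1}=0$. Its edges have type $j+1$, and we number them $1,\dots,n$ by increasing $x_j$, that is, starting from its head.

A \emph{puzzle} is a tiling of $T$ by the following pieces, with labels agreeing along common sides:
\begin{itemize}
\item unit triangles with all sides labelled $0$, or all labelled $1$;
\item rhombi made of two unit triangles. The \emph{middle} edge has no label. If it has type $i$, the sides of type $i+1$ are labelled $1$ and those of type $i-1$ are labelled $0$.
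\end{itemize}
The \emph{boundary} of a puzzle is $\bu$, where $u^j$ lists the edges of $S_j$ labelled $1$. Counting the edges of one type labelled $1$ shows that each $u^j$ has the same size $d$, and that
\begin{equation}\label{ecount}
d=\#\{\text{up pieces labelled }1\}-\#\{\text{down pieces labelled }1\}.
\end{equation}
The puzzle rule \cite[Theorem 1]{ktw} says that the number of puzzles with boundary $\bu$ is
\[c(\bu)=\int_{\gdn}[X(u^1)]\,[X(u^2)]\,[X(u^3)].\]
In particular there are none unless $\codim\bu=d(n-d)$. The example in \S\ref{sdet} confirms the direction in which we read the sides.

Given three flags, choose a basis adapted to each. For a vertex $v$ let $\Delta_v$ be the determinant of the first $v_1$, $v_2$, $v_3$ vectors of the three bases. The triple is \emph{generic} if no $\Delta_v$ vanishes. Its \emph{triple ratios} \cite[\S9]{fg} are
\begin{equation}\label{eratio}
t_v=\prod_{i=1}^3\frac{\Delta_{v-\alpha_i}}{\Delta_{v+\alpha_i}},
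\end{equation}
one for each of the $N=(n-1)(n-2)/2$ interior vertices. They do not depend on the bases, because
\begin{equation}\label{ebalance}
\{(v-\alpha_i)_j\}_{i=1,2,3}=\{(v+\alpha_i)_j\}_{i=1,2,3}\quad\text{for each }j.
\end{equation}

Let $f_1,\dots,f_n$ be the standard basis. A unique element of $PGL_n$ brings a generic triple to the \emph{normal form}
\[E^1_a=\langle f_1,\dots,f_a\rangle,\qquad E^2_a=\langle f_n,\dots,f_{n-a+1}\rangle,\qquad E^3_1=\langle f_1+\dots+f_n\rangle.\]
Only the $\Delta_v$ have to be inverted for this. The normal forms make up a smooth variety of dimension $N$. We recall the proof of the following fact from \cite{fg}, since we need it over any field.

\begin{lemma}\label{lnormal}
A generic triple in normal form is determined by its triple ratios.
\end{lemma}

\begin{proof}
Up to sign, $\Delta_{(a,b,c)}$ is the Pl\"ucker coordinate of $E^3_c$ on the columns $a+1,\dots,a+c$. Let $c\ge2$ and suppose $E^3_1,\dots,E^3_{c-1}$ known. The $t_{(a,b,c-1)}$ give all the ratios $\Delta_{(a,b-1,c)}/\Delta_{(a-1,b,c)}$, hence these coordinates up to a common scalar. They are linear functions of the $c$th basis vector, and they determine it modulo $E^3_{c-1}$. Indeed, we may take its first $c-1$ entries to be zero. If its first nonzero entry is in position $s$, the coordinate on the columns $s-c+1,\dots,s$ is nonzero.
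\end{proof}

\section{The solutions of a Schubert problem}\label{smain}

Let $K$ be $\mathbb{R}$, $\mathbb{C}$, or a field of any characteristic complete for a non-archimedean absolute value. Put $\varepsilon=2^{-170}$; we have not tried to optimize this constant. A generic triple over $K$ is \emph{small} if all $|t_v|<1$ in the non-archimedean case, and all $|t_v|<\varepsilon$ otherwise. We shall see that all nonzero values $t_v$ within these bounds occur.

\begin{theorem}\label{tmain}
Each puzzle $P$ determines a subspace $\Lambda_P$ whose Pl\"ucker coordinates lie in $\ZZ[[t_v]][\prod t_v^{-1}]$. For every small triple of flags in normal form, and every $d$ and $\bu$, these series converge and the following hold.
\begin{enumerate}
\item If $\codim\bu=d(n-d)$, then $X(\bu)$ is reduced and consists of the $K$-rational points $\Lambda_P$, where $P$ runs over the puzzles with boundary $\bu$. Different puzzles give different points.
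\item In general, every component of $X(\bu)$ has codimension $\codim\bu$.
\end{enumerate}
Rotating the puzzles corresponds to permuting the flags cyclically.
\end{theorem}

For instance, if all $t_v$ equal a prime $p$, all the solutions lie in $\mathbb{Q}_p$, even for $p=2$. The non-archimedean bound is sharp: for $n=3$ and $t_{(1,1,1)}=-1$ the three planes $E^j_2$ share a line. The theorem is proved in \S\ref{smainproof} from Theorems~\ref{tdet} and~\ref{twalk}.

\section{A determinantal formula for the flags of a puzzle}\label{sdet}

Fix a puzzle $P$ with boundary $\bu$, and weights $w_e\in K^*$ for all edges $e$ of $T$. For an interior vertex $p$ put
\[y_p=\prod_{e\text{ entering }p}w_e\Big/\prod_{e\text{ leaving }p}w_e.\]

A \emph{node} is a pair consisting of a unit triangle and a label that occurs on one of its sides. A triangular piece has one node, and each half of a rhombus has two. The nodes of up triangles are called \emph{generators}. If an edge $e$ separates an up triangle $U$ from a down triangle $D$, we draw \emph{links} across $e$, each of weight $w_e$:
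\begin{itemize}
\item if $e$ has label $a$, the single link $(U,a)$--$(D,a)$;
\item if $e$ is a middle edge, the three links $(U,0)$--$(D,0)$, $(U,1)$--$(D,1)$ and $(U,1)$--$(D,0)$.
\end{itemize}
Each node of a down triangle imposes a \emph{relation}: the weighted sum of the generators linked to it is zero. Let $W$ be the vector space with these generators and relations, and let $\Lambda\subset W$ be the span of the generators $(U,1)$.

If the $r$th edge $e$ of $S_j$ has label $a$ and belongs to the triangle $U$, put $b^j_r=w_e\cdot(U,a)$. Let $E^j_r\subset W$ be the span of $b^j_1,\dots,b^j_r$. For a vertex $v$, let $A_v$ be the matrix with a column for each generator, whose rows are the relations followed by the $b^j_r$ with $r\le v_j$. It is square, because there are $n$ more generators than relations.

The three sectors
\[R_i(v)=\{x : x_{i+1}\ge v_{i+1},\ x_{i-1}\le v_{i-1}\}\]
cover the plane and have disjoint interiors. For an edge $e$ of type $i$ put $m_v(e)=1$ if $e\subset R_i(v)$, and $m_v(e)=0$ otherwise. This function does not depend on $P$. We write $w^m=\prod_e w_e^{m(e)}$.

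\begin{theorem}\label{tdet}
For each vertex $v$,
\begin{equation}\label{edet}
\det A_v=\pm\, w^{m_v}\,F_v(y)\prod_{e\ \mathrm{middle}}w_e,
\end{equation}
where $F_v$ is a polynomial in the $y_p$ with constant term $1$ and coefficients in $\{0,\pm1\}$. If no $F_v(y)$ vanishes, then:
\begin{enumerate}
\item $\dim W=n$, and $E^1,E^2,E^3$ is a generic triple of flags with
\begin{equation}\label{et}
t_v=\eta_v\,y_v\,\Psi_v(y),\qquad \Psi_v=\prod_{i=1}^3\frac{F_{v-\alpha_i}}{F_{v+\alpha_i}},
\end{equation}
where the sign $\eta_v$ depends only on $P$ and $v$;
\item for each $j$, the $b^j_r$ with $r\in u^j$ form a basis of $\Lambda$. Thus $\Lambda$ lies in the open cell of each $X(u^j,E^j)$.
\end{enumerate}
\end{theorem}

The proof is in \S\ref{sdetproof}. Up to isomorphism, $(W,E^1,E^2,E^3,\Lambda)$ depends on $w$ only through $y$. To see this, consider the planar bipartite graph of unit triangles. The $y_p$ are the alternating products of the weights around its faces. So two systems of weights with the same $y$ differ by a scalar for each unit triangle and a scalar for each boundary edge, and these only rescale generators, relations and the $b^j_r$. Every $y$ occurs: give the edge from $p$ to $p+\alpha_1$ the weight $\prod_{s\ge1}y_{p+s\alpha_1}$, the product being over interior vertices, and give all other edges weight $1$.

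\begin{example}
Let $n=2$. Put a rhombus at the corner $(2,0,0)$, a triangle labelled $1$ at $(0,2,0)$, and one labelled $0$ at $(0,0,2)$. Call the generators of the rhombus $g_0,g_1$ and those of the triangles $g_1',g_0'$. With all weights $1$ the relations are
\[g_1+g_1'=0,\qquad g_0+g_1+g_0'=0.\]
The three bases are $(g_0',g_1)$, $(g_0,g_1')$ and $(g_1',g_0')$. So $\bu=((2),(2),(1))$ and $\Lambda=E^3_1$, in agreement with $c(\bu)=1$. Without the third link across the middle edge, $E^1_1$ and $E^2_1$ would coincide.
\end{example}

\section{Proof that the puzzles give all the solutions}\label{smainproof}

We deduce Theorem~\ref{tmain} from Theorems~\ref{tdet} and~\ref{twalk}.

\subsection*{Construction of $\Lambda_P$}
Substitute $y_v=t_vz_v$ in \eqref{et}. The equations become
\begin{equation}\label{efix}
z_v=\eta_v/\Psi_v(tz).
\end{equation}
Each $\Psi_v$ is a power series over $\ZZ$ with constant term $1$. So iteration gives a unique solution $z_v\in\ZZ[[t]]$, with constant term $\eta_v$. In the non-archimedean case it converges when all $|t_v|<1$, and then $|y_v|=|t_v|$ and $|F_v(y)|=1$.

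Over $\mathbb{C}$, Theorem~\ref{twalk} says that $F_v\ne0$ and $|\Psi_v^{-1}-1|\le1/4$ on the polydisc of radius $4\varepsilon$. Let all $|t_v|<\varepsilon$. The right side of \eqref{efix} maps the polydisc $|z_v|\le2$ to itself. By Cauchy's estimate its Lipschitz constant there, in the maximum norm, is at most $\varepsilon\cdot(1/4)/(2\varepsilon)=1/8$. So the iterates converge uniformly in $t$. The limit is holomorphic, has the formal solution as its Taylor series, and is real for real $t$.

In either case $P$, with these values $y_v=t_vz_v$, presents a generic triple with triple ratios $t$. By Lemma~\ref{lnormal} its normal form is the given triple. Let $\Lambda_P$ be the image of $\Lambda$. The construction works over $\ZZ[y_v^{\pm1},F_v^{-1}]$, so the Pl\"ucker coordinates of $\Lambda_P$ are convergent series of the stated kind. It also commutes with rotation. By Theorem~\ref{tdet}, $\Lambda_P$ is a point of $X(\bu)$ in the three open cells.

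\subsection*{Transversality}
Let $Z\subset\gdn\times\Fl^3$ consist of the $(\Lambda,E^1,E^2,E^3)$ with $\Lambda\in X(u^j,E^j)$ for all $j$, and let $\pi:Z\to\Fl^3$ be the projection. Its fibres are the schemes $X(\bu)$. As a bundle over $\gdn$, the variety $Z$ has for fibre a product of three Schubert varieties of $\Fl$. So it is irreducible, smooth where $\Lambda$ is in the open cells, and of dimension $\dim\Fl^3+d(n-d)-\codim\bu$. This equals $\dim\Fl^3$ when $\bu$ is the boundary of a puzzle.

The map $y\mapsto t$ has the inverse found above, so its differential is invertible at our point. Hence the same is true of the map from $y$ to the normal form. Together with the action of $PGL_n$, this gives a map to $\Fl^3$ which has surjective differential and, by Theorem~\ref{tdet}, lifts to $Z$. Therefore $\pi$ is \'etale at $\Lambda_P$, and $\Lambda_P$ is a reduced isolated point of $X(\bu)$.

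\subsection*{Distinctness}
Suppose that $P$ and $P'$ have boundary $\bu$ and that $\Lambda_P=\Lambda_{P'}$ for one small triple. Let $\mathcal A$ be the subring of $\ZZ[[t]][\prod t_v^{-1}]$ generated by the series $y_v^{\pm1}$ and $F_v^{-1}$ of both puzzles. It is a domain, and evaluation at our triple is a homomorphism $\mathcal A\to K$. Lemma~\ref{lnormal}, over the fraction field, shows that the two puzzles define the same flags over $\mathcal A$. So $\Lambda_P$ and $\Lambda_{P'}$ are two sections of the pullback of $\pi$ to $\operatorname{Spec}\mathcal A$. They agree at a point where this pullback is unramified, hence on a nonempty open set, hence everywhere.

We may therefore choose the field and the triple. Take a complete non-archimedean field and weights $w$ such that all $|y_p|<1$ and the $\log|w_e|$ are linearly independent over $\mathbb{Q}$. Use these weights for $P$. The values $y'$ with which $P'$ presents the same flags have $|y'_p|=|y_p|$, so they come from weights with $|w'_e|=|w_e|$. Primes will refer to $P'$. There is an isomorphism $\phi:W\to W'$ carrying the flags to the flags and $\Lambda$ to $\Lambda'$. Write
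\[\phi(b^j_r)\equiv c^j_r\,b'^j_r \pmod{E'^j_{r-1}}.\]
By \eqref{edet}, $|\det A_v/\det A'_v|$ does not depend on $v$. Neither then does $\prod_j\prod_{r\le v_j}|c^j_r|$. Comparing neighbouring vertices gives $|c^j_r|=|c^k_1|$ whenever $j\ne k$. So all the $|c^j_r|$ are equal.

Let $\omega_j\in\bigwedge^d\Lambda$ be the product of the $b^j_r$ with $r\in u^j$. As $\phi(\Lambda)=\Lambda'$, we have $\phi(\omega_j)=\prod_{r\in u^j}c^j_r\cdot\omega'_j$. Hence $|\omega_j/\omega_k|=|\omega'_j/\omega'_k|$. Lemma~\ref{lread} below says that $|\omega_j/\omega_k|=|w^{\nu_j-\nu_k}|$, where for an edge $e$ of type $i$
\begin{equation}\label{enu}
(\nu_{i-1}(e),\nu_i(e),\nu_{i+1}(e))=
\begin{cases}
(0,0,0)&\text{if $e$ has label $0$,}\\
(1,0,0)&\text{if $e$ has label $1$,}\\
(1,0,1)&\text{if $e$ is a middle edge.}
\end{cases}
\end{equation}
By the independence of the $\log|w_e|$, the differences $\nu_j-\nu_k$ are the same for $P$ and $P'$. They distinguish the three cases of \eqref{enu}. So $P=P'$.

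\subsection*{There are no other points}
Extend scalars to the algebraic closure. Let $Q$ be the quotient bundle on $\gdn$. By the Kempf--Laksov form of the equivariant Giambelli formula \cite[Theorem 14.3]{f}, the locus $\Lambda\in X(u,E)$ in $\gdn\times\Fl$ has class
\[\det\big(c_{n-d+k-u_i}(Q-E_{u_i})\big)_{1\le i,k\le d}.\]
Expanding each row writes this as a sum over $u'\ge u$ of $[X(u')]$ times a class on $\Fl$, the coefficient of $[X(u)]$ being $1$. Therefore
\begin{equation}\label{epush}
\pi_*[Z]=\sum_{\bu'\ge\bu}c(\bu')\,\beta_{\bu'},
\end{equation}
with classes $\beta_{\bu'}$ on $\Fl^3$ and $\beta_\bu=1$.

Suppose first that $c(\bu)>0$. By \eqref{epush}, $\pi$ is generically finite of degree $c(\bu)$. Its Stein factorization gives a finite map of that degree from an irreducible variety onto the normal variety $\Fl^3$. So each fibre of $\pi$ has at most $c(\bu)$ connected components. We have found $c(\bu)$ reduced isolated points in ours. They are the whole fibre, and they lie in the open cells.

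Now let $\bu$ be minimal among the triples with $X(\bu)\neq\emptyset$ for our flags. Then $X(\bu)$ is a projective scheme inside an affine cell, so it is finite. Thus $\pi$ is generically finite onto its image, and $\pi_*[Z]\ne0$. By \eqref{epush} some $\bu'\ge\bu$ has $c(\bu')>0$. But $X(\bu)\subset X(\bu')$, and the latter lies in the open cells of $\bu'$. So $\bu'=\bu$. Every minimal triple therefore has $c(\bu)>0$ and $\codim\bu=d(n-d)$. A triple of this codimension with $X(\bu)\ne\emptyset$ must then be minimal, and part (1) follows.

For part (2) we show by induction on $\bu$ that a nonempty $X(\bu)$ has dimension at most $d(n-d)-\codim\bu$; the opposite inequality is automatic for each component. If $X(\bu)$ is finite, this holds because $\bu$ lies above a minimal triple. A component of dimension $s>0$ meets the boundary of the cell of $u^1$, which is a hyperplane section, in dimension at least $s-1$. By induction $s-1\le d(n-d)-\codim\bu-1$. \qed

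\section{Proof of the determinantal formula}\label{sdetproof}

Fix $v$. We regard the single entry of a row $b^j_r$ of $A_v$ as a link across the corresponding boundary edge. The terms of $\det A_v$ then correspond to the perfect matchings of rows with generators. For a matching, let $m(e)$ be the number of its links across $e$, diminished by $1$ if $e$ is a middle edge. Its term is $\pm w^m\prod_{e\text{ middle}}w_e$. Observe that:
\begin{itemize}
\item the values of $m$ around each unit triangle add up to $1$;
\item $m(e)\in\{0,1\}$ on labelled edges, while $m(e)=-1$ is possible on middle edges;
\item on $S_j$, we have $m=1$ exactly on the first $v_j$ edges;
\item the links used at the nodes of a piece are determined by the values of $m$ on its sides, since the three links inside a rhombus form a path.
\end{itemize}
In particular $m$ determines the matching. We show that $m_v$ comes from a matching $M_v$, and that every other term is a multiple of its term by a monomial in $y$.

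\subsection*{The leading matching}
The boundary of $R_i(v)$ contains no edge of type $i$. So a unit triangle in $R_i(v)$ has exactly one edge with $m_v=1$, the one of type $i$. On $S_j$ the function $m_v$ selects the edges with $x_j\le v_j$, as required. Take the links across the labelled edges with $m_v=1$. It remains to complete the matching inside each rhombus.

By symmetry let the middle edge have type $1$, and call the halves $U$ and $D$. The sides of type $2$ have label $1$, and those of type $3$ have label $0$. One half lies in $R_1$ only if the other does, and then we use $(U,0)$--$(D,0)$ and $(U,1)$--$(D,1)$. If both lie in $R_2$ we use the first of these, and if both lie in $R_3$ the second. If $U\subset R_3$ and $D\subset R_2$ we use $(U,1)$--$(D,0)$. The last case, $U\subset R_2$ and $D\subset R_3$, would need the link that is missing. It does not occur: $x_1\le v_1$ on $R_2$ and $x_1\ge v_1$ on $R_3$, whereas $x_1$ is larger inside $U$ than inside $D$. This constructs $M_v$.

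\subsection*{The other matchings}
Let $m$ come from any matching. The function $m-m_v$ has sum zero around each unit triangle and vanishes on the boundary. So there is an integer function $h$ on the vertices, zero on the boundary, with
\[h(q)-h(p)=m(e)-m_v(e)\quad\text{for each edge $e$ from $p$ to $q$}.\]
Then $w^{m-m_v}=\prod_p y_p^{h(p)}$. Formula \eqref{edet} follows once we show that $h\ge0$.

Let $p$ be an interior vertex, say in $R_1(v)$. The vertices $p-\alpha_2$ and $p-\alpha_3$ are again in $R_1(v)$, and $m_v=0$ on the two edges from them to $p$. These edges cannot both be middle edges. If they were, the edge from $p$ to $p+\alpha_1$ would be a side of both rhombi. It would be labelled $0$ by the rhombus with middle edge of type $2$, and $1$ by the other. So $m\ge0$ on one of the two edges, and
\[h(p)\ge h(p-\alpha_j)\quad\text{for $j=2$ or $j=3$.}\]
Each such step increases $x_2-x_3$. Repeating it we reach the boundary, where $h=0$. This proves \eqref{edet}.

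\subsection*{The flags}
Suppose that no $F_v(y)$ vanishes. Then every $A_v$ is invertible. So $\dim W=n$, the triple is generic, and we may take $\Delta_v=\det A_v$. To prove \eqref{et} we compute the exponent of $w_e$ in $\prod_i w^{m_{v-\alpha_i}-m_{v+\alpha_i}}$. By symmetry let $e$ have type $1$, and let $x$ be its midpoint. Let $a_s$ and $b_s$ be the truth values of $x_2>v_2+s$ and $x_3<v_3+s$. The exponent is
\begin{multline*}
(a_{-1}b_1+a_0b_{-1}+a_1b_0)-(a_1b_{-1}+a_0b_1+a_{-1}b_0)\\
=(a_{-1}-a_0)(b_1-b_0)-(a_0-a_1)(b_0-b_{-1}).
\end{multline*}
This is $1$ if $x=v-\alpha_1/2$, it is $-1$ if $x=v+\alpha_1/2$, and it is $0$ otherwise. It is therefore the exponent of $w_e$ in $y_v$, and part (1) is proved.

\subsection*{The subspace}
Let $v$ be the corner with $v_j=n$. The relations $(D,1)$ and the rows $b^j_r$ with $r\in u^j$ involve only generators $(U,1)$. By \eqref{ecount} there are as many of these rows as of these generators. So $A_v$ is block triangular, with a square diagonal block $C_j$ for the label $1$. Since $C_j$ is invertible, every generator $(U,1)$ equals in $W$ a combination of the $b^j_r$ with $r\in u^j$. These are part of a basis of $W$. This proves part (2). \qed

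\medskip
The same blocks give the fact that was used to tell puzzles apart.

\begin{lemma}\label{lread}
If $K$ is non-archimedean and all $|y_p|<1$, then $|\omega_j/\omega_k|=|w^{\nu_j-\nu_k}|$, with $\nu_j$ as in \eqref{enu}.
\end{lemma}

\begin{proof}
We have $\omega_j/\omega_k=\pm\det C_j/\det C_k$. Let $v$ be the corner with $v_j=n$. The terms of $\det A_v$ are the products of a term from each diagonal block, and the term of $M_v$ is strictly the largest. So its part in $C_j$ is strictly the largest term of $\det C_j$. Now $m_v$ selects all edges of type $j+1$. Hence this part has one link across each edge of type $j+1$ labelled $1$. It also has one across each middle edge whose rhombus has its sides labelled $1$ unselected, that is, each middle edge of type other than $j$. Its weight is $w^{\nu_j}$.
\end{proof}

\section{Closed walks bound the correction}\label{swalk}

The polynomials $F_v$ involve a number of variables that grows with $n$, and we do not bound them individually. What stays close to $1$ is the ratio $\Psi_v$, from which the contributions far from $v$ cancel.

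\begin{theorem}\label{twalk}
For every $n$ and every puzzle, on the complex polydisc $|y_p|\le4\varepsilon$ no $F_v$ vanishes, and $|\Psi_v^{-1}-1|\le1/4$ for each interior vertex $v$.
\end{theorem}

\begin{proof}
Put $\rho=4\varepsilon=2^{-168}$ and $s=2\rho^{1/12}=2^{-13}$. Assume at first that all $y_p\ne0$. Index the rows of $A_v$ by their partners in $M_v$, and divide each row by its diagonal entry. The result is $1+B_v$, where $B_v$ has zero diagonal and at most two nonzero entries in each row. We have $F_v=\det(1+B_v)$.

A simple cycle of length $L$ in $B_v$ changes $M_v$ into another matching, and its weight is the corresponding monomial $\prod y_p^{h(p)}$. Each generator on the cycle changes its link. So its piece has a side with $m\ne m_v$, and hence a vertex with $h>0$. A vertex lies on at most six pieces, each with at most two generators. Therefore $\sum h(p)\ge L/12$. Since closed walks decompose into simple cycles, the weight of any closed walk of length $L$ is a monomial in $y$ of absolute value at most $\rho^{L/12}$. At most $2^L$ such walks start at a given generator. Thus $B_v$ has spectral radius at most $s$, and
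\begin{equation}\label{elog}
\log F_v=\sum_{L\ge1}\frac{(-1)^{L-1}}{L}\operatorname{tr}B_v^L .
\end{equation}
The series converges uniformly, so the identity extends to the whole polydisc, and $F_v\neq0$ there.

Now let $v$ be interior, and add the six series \eqref{elog} for the vertices $v'=v\pm\alpha_i$ with the signs of \eqref{et}. Record a closed walk as a sequence $g_0,r_0,g_1,r_1,\dots,g_L=g_0$ of generators and relations. Its weight does not depend on $v'$. It occurs for $v'$ exactly when all the links $g_k$--$r_k$ belong to $M_{v'}$. This condition depends only on the values of $m_{v'}$ on the edges of the pieces containing the $g_k$. Let $\Gamma$ be the set of midpoints of those edges.

Call an index $j$ \emph{active} if $|x_j-v_j|<1$ for some $x\in\Gamma$. The values of $m_{v'}$ are decided by comparing half-integers $x_j$ with $v'_j$, and for inactive $j$ the outcome is the same for all six $v'$. If at most one index $j$ is active, the occurrence of the walk depends only on $v'_j$. Its contributions then cancel by \eqref{ebalance}.

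If two indices are active, two coordinates of the centre of the triangle of $g_0$ are within $L+3$ of those of $v$. This leaves at most $2(2L+7)^2\le162L^2$ choices for $g_0$. Consequently
\[|\log\Psi_v|\le\sum_{L\ge1}\frac{6\cdot162L^2s^L}{L}=\frac{972\,s}{(1-s)^2}<\frac18,\]
and the theorem follows.
\end{proof}

The resulting method of solution is efficient. Let the $t_v$ be nonzero Gaussian rationals with $|t_v|<\varepsilon$, and fix one puzzle. A step of the iteration \eqref{efix} evaluates $O(n^2)$ determinants of size $O(n^2)$ and divides the error by at least $8$. Perform $O(k)$ steps, rounding $z$ to $O(k)$ bits after each. Theorem~\ref{tdet} then gives an exact solution for flags whose triple ratios are within relative error $2^{-k}$ of the prescribed ones. The time is polynomial in $n$, $k$ and the size of the input, however many other solutions there are.

\section{More than three flags}\label{spoly}

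Triangulate a convex $\ell$-gon by diagonals, and identify each triangle with $T$ so that its sides run counterclockwise. A diagonal then has two copies, with opposite directions, and each copy carries its own weights. A puzzle on the polygon is a puzzle in each triangle, with labels agreeing on the diagonals. Its boundary $(u^1,\dots,u^\ell)$ is read on the outer sides, each from its head. By the puzzle rule and Poincar\'e duality, the number of such puzzles is $\int\prod_j[X(u^j)]$.

Attach the flag $E^j$ to the $j$th outer side, and also to the corner at the head of that side. Call the flags generic if the triple at the corners of each triangle is generic.

\begin{theorem}\label{tpoly}
There are coordinates $t_p$ on generic $\ell$-tuples of flags, indexed by the interior vertices of the polygon, for which parts (1) and (2) of Theorem~\ref{tmain} hold for $\ell$ flags, the $\Lambda_P$ again being given by integer Laurent series. They are obtained from the Fock--Goncharov coordinates by an invertible monomial substitution. The non-archimedean bound remains $|t_p|<1$. Over $\mathbb{R}$ and $\mathbb{C}$, the constant $\varepsilon$ is replaced by one depending on $n$ and $\ell$.
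\end{theorem}

\begin{proof}
Take the generators and relations of all the triangles. For each unit edge of a diagonal add the relation $b+b'=0$ between the vectors of its two copies.

Let $a=(a_1,\dots,a_\ell)$ be nonnegative integers with sum $n$. Define $A_a$ and $\Delta_a$ using the first $a_j$ vectors of each outer side. For a side $\sigma$ of a triangle, let $r_\sigma(a)$ be the sum of the $a_j$ over the outer sides that are equal to $\sigma$ or lie beyond it. In each triangle put $m_a=m_v$, where $v_j=r_{S_j}(a)$. On the two copies of a diagonal $m_a$ selects complementary sets of edges, so the matchings $M_v$ fit together.

Any other matching has a height function $h$ on the polygon, zero on its boundary. On a diagonal $h\ge0$, because $h$ vanishes at both ends and $m_a$ selects the edges nearest the head. The descent of \S\ref{sdetproof} then gives $h\ge0$ in each triangle. So \eqref{edet} holds for every $a$. Part (2) of Theorem~\ref{tdet} follows as before, since each diagonal adds $d$ relations with label $1$.

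Consider a triple ratio of one triangle. In any other triangle, $m_a$ depends on at most one of the three varying entries of $a$, so these contributions cancel by \eqref{ebalance}. Hence \eqref{et} holds for the vertices inside the triangles.

Next let a diagonal have the flags $i,j$ at its ends and $k,l$ at the opposite corners, named so that it separates the outer sides $i,k$ from $j,l$. Write $e_1,\dots,e_\ell$ for the unit vectors. For $0<c<n$ and $a=ce_i+(n-c)e_j$, the Fock--Goncharov coordinate is, up to sign and inversion,
\[Y=\frac{\Delta_{a+e_k-e_i}\,\Delta_{a+e_l-e_j}}{\Delta_{a+e_k-e_j}\,\Delta_{a+e_l-e_i}}.\]
In a basis adapted to $E^i$ and $E^j$, these numbers determine the line $E^l_1$ from the line $E^k_1$. So Lemma~\ref{lnormal} extends to the polygon.

The exponent of the leading monomial of $Y$ has sum zero around each unit triangle. Any side other than our diagonal separates at most one of $i,j,k,l$ from the rest, so the exponent vanishes on its edges. On our diagonal, $a_i+a_k$ takes the values $c,c$ in the numerator and $c+1,c-1$ in the denominator. The height function of the exponent is therefore $\pm1$ at one vertex $p$ of the diagonal, and zero at all other vertices on sides of triangles. Thus the leading monomial is $y_p^{\pm1}$ times a monomial, independent of the puzzle, in the $y_q$ with $q$ inside triangles. Divide $Y$ by the same monomial in the $t_q$, invert if necessary, and call the result $t_p$. As $c$ varies, $p$ runs through the inner vertices of the diagonal.

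We now have $t_p=\pm y_p\Psi_p(y)$ for every interior vertex $p$, with $\Psi_p$ a Laurent monomial in the $F_a$. There are finitely many puzzles, so the conclusion of Theorem~\ref{twalk} holds on some polydisc by continuity. The argument of \S\ref{smainproof} applies, with one addition to the proof of distinctness. For $a=ne_j$, the function $m_a$ selects in each triangle the edges parallel to the side that faces the outer side $j$. Every side of every triangle faces some outer side. So the ratios $\omega_j/\omega_k$ again determine, through \eqref{enu}, the kind of every edge.
\end{proof}

\end{document}
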